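\documentclass[12pt,reqno]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=2.2cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\def\leq{\leqslant}
\def\geq{\geqslant}
\newcommand{\A}{\mathbb{A}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Lax}{\mathcal{L}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Herm}{Herm}
\DeclareMathOperator{\Sym}{Sym}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{mtheorem}{Theorem}
\renewcommand{\themtheorem}{\Alph{mtheorem}}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
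\numberwithin{equation}{section}

\begin{document}

\title[Integrable cubic potentials]{Jordan algebras and the classification\\ of real integrable cubic potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 37J35; Secondary 37J30, 17C20, 70H06}
\keywords{H\'enon--Heiles systems, homogeneous potentials, idempotents, Kovalevskaya exponents, Jordan algebras, Lam\'e equation}

\begin{abstract}
We determine, in every dimension, the real cubic forms $V$ for which Newton's equation $\ddot z=\nabla V(z)$ is integrable with meromorphic first integrals, noncommutative integrability being allowed. They are the orthogonal sums of potentials from two families, both built from simple Euclidean Jordan algebras. The first family extends the Sawada--Kotera and Korteweg--de Vries cases of the H\'enon--Heiles system. The second contains the Kaup--Kupershmidt case, a three-dimensional potential of Przybylska, and infinitely many potentials that appear to be new. The whole potential is recovered from the resonances of the Kovalevskaya exponents at one maximum point of $V$ on the unit sphere.
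\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Cubic potentials and commutative algebras}
Let $V$ be a real cubic form on a Euclidean space $\A$, and consider Newton's equation
\begin{equation}\label{eq:newton}
\ddot z=\nabla V(z),\qquad H=\tfrac12|\dot z|^{2}-V(z).
\end{equation}
In the plane this is the homogeneous H\'enon--Heiles system. It has three classical integrable cases,
\begin{equation}\label{eq:HH}
\tfrac13x^{3}+xy^{2},\qquad \tfrac13x^{3}+\tfrac16xy^{2},\qquad \tfrac13x^{3}+\tfrac1{16}xy^{2},
\end{equation}
which Fordy \cite{Fordy} identified with stationary flows of the Sawada--Kotera, Korteweg--de Vries and Kaup--Kupershmidt equations of order five.

\begin{definition}\label{def:int}
We call $V$ \emph{integrable} if \eqref{eq:newton} has meromorphic first integrals on the complexified phase space whose generic common level sets are isotropic.
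\end{definition}

Lagrangian level sets correspond to Liouville integrability, and the general case is the noncommutative integrability of Mishchenko and Fomenko \cite{MF}.

To list the integrable homogeneous polynomial potentials of a given degree in a given dimension is a basic open problem; it is stated in this form by Przybylska \cite{Pr3}. For cubic potentials it was solved in the plane by Maciejewski and Przybylska \cite{MP04}, and the case of three variables was treated in \cite{Pr1,Pr2,Pr3}. These papers enumerate the possible spectra of the Hessian at all Darboux points simultaneously, which is practicable only in low dimensions \cite[Section~7]{MP09}. In this paper we solve the problem for real cubic potentials in all dimensions.

It is convenient to regard $\A$ as a commutative algebra, with the product defined by $\ip{xy}{z}=\frac12d^{3}V(x,y,z)$. The operators $L(x)y=xy$ are self-adjoint, and
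\[
V(z)=\tfrac13\ip{z}{z^{2}},\qquad \nabla V(z)=z^{2},\qquad \operatorname{Hess}V(z)=2L(z).
\]
Thus \eqref{eq:newton} reads $\ddot z=z^{2}$. Subalgebras are invariant subspaces of this equation. The orthogonal complement of an ideal is an ideal, and such a pair corresponds to a splitting of $V$ into two potentials that do not interact.

\subsection{Two families}
Let $J$ be a simple Euclidean Jordan algebra. Thus $J$ is $\R$, a spin factor, an algebra $\Herm_{r}\FF$ of Hermitian matrices over $\FF=\R,\CC,\HH$, or the Albert algebra $\Herm_{3}\OO$; see \cite{FK,Jacobson}. We write $X\circ Y$ for its product, normalize the trace so that primitive idempotents have trace $1$, and put $|X|^{2}=\tr X^{2}$.

A \emph{module} is a Euclidean space $M$, possibly zero, with a unital Jordan homomorphism $\varrho$ from $J$ to the algebra $\Sym M$ of symmetric operators. The first family consists of the forms
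\begin{equation}\label{eq:V}
V_{J,M}(X,b)=\tfrac13\tr X^{3}+\tfrac16\ip{\varrho(X)b}{b},\qquad (X,b)\in J\oplus M .
\end{equation}
For the second family fix a primitive idempotent $e\in J$ and write $X=xe+y+Z$, where $x\in\R$, $e\circ y=\frac12y$ and $e\circ Z=0$. For $l\geq0$ and $(X,u)\in J\oplus\R^{l}$ put
\begin{equation}\label{eq:W}
W_{J,l}(X,u)=\tfrac13\tr Z^{3}+2\tr(Z\circ y^{2})+\tfrac{\sqrt2}{12}\,x\bigl(16x^{2}+15|y|^{2}+3|u|^{2}\bigr).
\end{equation}

\begin{mtheorem}\label{mthm:A}
For a real cubic form $V$ on a Euclidean space $\A$ the following are equivalent.
\begin{itemize}
\item[(i)] $V$ is integrable.
\item[(ii)] $V$ is integrable with rational first integrals.
\item[(iii)] $\A$ is an orthogonal sum of subspaces, and $V$ is a sum of forms on these subspaces, each of which is isometric to a real multiple of some $V_{J,M}$ or $W_{J,l}$.
\end{itemize}
In particular, a form that does not satisfy \textup{(iii)} is not Liouville integrable with meromorphic first integrals.
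\end{mtheorem}

\begin{example}
The first potential in \eqref{eq:HH} splits after a rotation. The second is $V_{\R,\R}$, and the third is a multiple of $W_{\R,1}$. For $J=\Herm_{2}\R$ and $l=1$ we get, in orthonormal coordinates on $\R^{4}$,
\begin{equation}\label{eq:four}
\frac{4\sqrt2}{3}\,x^{3}+\frac{x(5y^{2}+u^{2})}{2\sqrt2}+y^{2}z+\frac13\,z^{3}.
\end{equation}
Its restriction to $u=0$ is one of the potentials found by Przybylska \cite{Pr1,Pr2}. We have not found \eqref{eq:four}, or the forms $W_{J,l}$ with $J$ of rank at least three, in the literature.
\end{example}

\subsection{Maximal idempotents and Kovalevskaya exponents}
Multiplying $V\neq0$ by a constant, we may assume that the maximum of $\ip{z}{z^{2}}$ on the unit sphere is $1$. A maximum point $e$ then satisfies $e^{2}=e$, and we call it a \emph{maximal idempotent}. The second variation gives $L(e)\leq\frac12$ on $e^{\perp}$.

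Write the eigenvalues of $12L(e)$ as $n(n+1)$ with $\operatorname{Re}n\geq-\frac12$. We call $n$ an \emph{index} of $e$, and denote the eigenspace by $\A_{n}$. Thus $\A_{3}=\R e$, and the other real indices are at most $2$. The Kovalevskaya exponents of the solution $6e/t^{2}$ on $\A_{n}$ are $2-n$ and $3+n$. On the way to Theorem~\ref{mthm:A} we prove the following result.

\begin{mtheorem}\label{mthm:B}
Let $e$ be a maximal idempotent of an integrable potential.
\begin{itemize}
\item[(i)] The indices on $e^{\perp}$ all lie in $\{0,1,2\}$, or all lie in $\{0,\frac12,\frac32\}$.
\item[(ii)] Near $e$, the maximal idempotents form a real analytic manifold with tangent space $\A_{2}$, along which the restriction of $V$ to the sphere is Morse--Bott.
\item[(iii)] The idempotent $e$ lies in an ideal on which $V$ is some $V_{J,M}$ if all indices are integers, and a multiple of some $W_{J,l}$ otherwise.
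\end{itemize}
\end{mtheorem}

\subsection{Relation to earlier work}
The starting point is an idea of Fox and Tkachev \cite{FT}, who study cubic forms with radial $\infty$-Laplacian. They read the spectrum of $L(e)$ as a set of Kovalevskaya exponents, and show that a global quantity vanishes by examining the resonant monomials in its lowest-order part at a single idempotent. They also prove that the idempotents form a manifold, because the bifurcation equations hold to all orders. Both arguments rest on the polynomial identity defining their class, and they observe that for this class \eqref{eq:newton} is not Liouville integrable in dimension two or more. Here no identity is given in advance. We apply the resonance argument to the Hamiltonian of the monodromy around a pole (Theorem~\ref{thm:nolog}). Its vanishing yields both the idempotent manifold and the identities from which the algebra is reconstructed.

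The obstructions to integrability come from the theory of Morales-Ruiz, Ramis and Sim\'o \cite{MR,MRS,AZ}. An extremal Darboux point was combined with higher variational equations by Combot \cite{Combot}, for planar potentials of degree $-1$. The use of circular geodesics in Subsection~\ref{ssec:int} is familiar from the theory of planar geodesic immersions \cite{Sakamoto}.

The Lax pair of the first family is not new. It is that of the stationary Jordan KdV equation of Svinolupov \cite{Svinolupov}, with a source as in \cite{AR}; see also \cite{BS} for the matrix case. We derive integrability from it by writing the symplectic form as a residue, in the manner of Krichever and Phong \cite{KP}. The transformation in Section~\ref{sec:W} extends the known relation between the first and third potentials in \eqref{eq:HH}; see \cite{RGC,BR}.

\subsection{Organization}
Section~\ref{sec:mon} sets up the monodromy and two lemmas on periods. Section~\ref{sec:fusion} excludes most indices. Section~\ref{sec:nolog} shows that there are no logarithms at the poles, and Section~\ref{sec:alg} proves Theorem~\ref{mthm:B} and the necessity in Theorem~\ref{mthm:A}. The two families are shown to be integrable in Sections~\ref{sec:V} and \ref{sec:W}.

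\medskip\noindent\textbf{Conventions.}~
The inner product is extended bilinearly to the complexification. We put $N=12L(e)$ and $N_{n}=n(n+1)$, and write $(x)_{n}$ for the component of $x$ in $\A_{n}$. For $v\in\A_{n}$ we have $(v^{2})_{3}=\frac1{12}N_{n}|v|^{2}e$. The symplectic form is $\omega=\sum d\dot z_{i}\wedge dz_{i}$.

\section{The monodromy at an idempotent}\label{sec:mon}

In Sections~\ref{sec:mon}--\ref{sec:alg} we assume only that $\A$ is a \emph{subalgebra} of the algebra of an integrable potential. This hypothesis passes to subalgebras, which allows induction.

\subsection{Lam\'e equations}
Let $\wp$ be the Weierstrass function with $\dot\wp^{2}=4\wp^{3}-1$. Then $\ddot\wp=6\wp^{2}$ and $\wp\in t^{-2}+t^{4}\R[[t^{6}]]$. Every nonzero idempotent $e$, real or complex, gives the solution $z_{0}=6\wp e$. On an eigenvector of index $n$ the variational equation is
\begin{equation}\label{eq:lame}
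\ddot w=n(n+1)\wp\,w .
\end{equation}

Let $\Omega$ be the universal cover of the plane punctured at the poles of $\wp$. Let $\Pi$ be the group of all lifts to $\Omega$ of the maps $t\mapsto\alpha t+\beta$, where $\alpha^{6}=1$ and $\beta$ is a period. The quotient $\Omega/\Pi$ is the line with coordinate $\wp^{3}$ and two orbifold points. So $\Pi$ is the free product $\Z_{2}*\Z_{3}$, generated by a rotation $\iota$ about a zero of $\dot\wp$ and a rotation $\sigma$ about a zero of $\wp$. Its commutator subgroup $\Gamma$ consists of the lifts of translations, and is the fundamental group of the phase curve of $z_{0}$. Let $\tau\in\Pi$ be the rotation through $\pi/3$ about the pole $t=0$. The group $\Pi$ acts by pull-back on the space $U_{n}$ of solutions of \eqref{eq:lame}.

The group $\Gamma$ acts on the formal manifold of solutions of \eqref{eq:newton} near $z_{0}$, preserving $\omega$ and $H$. We use the following known facts.

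\begin{theorem}[\cite{MR,MRS,AZ}]\label{thm:MR}
Let $e$ be a nonzero real or complex idempotent.
\begin{itemize}
\item[(i)] Any two elements of $\Gamma$ with unipotent linear parts act by commuting formal maps.
\item[(ii)] For every index $n$ of $e$, the number $(2n+1)/6$ is rational, with reduced denominator $2$, $3$, $4$, $5$ or $6$.
\end{itemize}
\end{theorem}

Indeed, for an integrable system the differential Galois group of the variational equation of any order has an abelian identity component. This is proved in \cite{MRS} for Liouville integrability, and in \cite[Theorem~1]{AZ} in a generality that includes Definition~\ref{def:int}. The Zariski closure of the monodromy group on jets therefore has an abelian identity component, and so does its restriction to the solutions lying in a subalgebra. Unipotent elements belong to the identity component, whence (i). Part (ii) is the Morales-Ruiz--Ramis table for degree three \cite{MR}; it lists the cases in which the monodromy of \eqref{eq:lame} is virtually solvable.

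From now on $e$ is a maximal idempotent. For $n\leq2$ we are left with the following cases, where the groups are read off from Schwarz's list.
\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{llcl}
\hline
index $n$ & $\Pi$ on $\PP U_{n}$ & order of $\tau$ on $\PP U_{n}$ & $\Gamma$ on $U_{n}$\\
\hline
$0,\ 2$ & reducible & $6$ & unipotent\\
$1$ & $S_{3}$ & $2$ & $\Z_{3}$\\
$\frac12,\ \frac32$ & tetrahedral & $3$ & quaternion group $Q_{8}$\\
$\frac14,\ \frac74$ & octahedral & $4$ & binary tetrahedral\\
$\frac1{10},\ \frac7{10},\ \frac{13}{10},\ \frac{19}{10}$ & icosahedral & $5$ & binary icosahedral\\
\hline
\end{tabular}
\end{center}
We call the indices in the last three rows \emph{polyhedral}. On $U_{0}$, $U_{2}$ and $U_{3}$ the group $\Gamma$ acts by shears that fix $1$, $\wp$ and $\dot\wp$, respectively. The space $U_{n}$ has a basis of eigenvectors of $\tau$,
\[
w_{n}^{-}\in t^{-n}\bigl(1+t^{6}\R[[t^{6}]]\bigr),\qquad w_{n}^{+}\in t^{n+1}\bigl(1+t^{6}\R[[t^{6}]]\bigr),
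\]
with Wronskian $2n+1$. The shears are not all trivial, since otherwise $w_{n}^{+}$ would be a nonconstant elliptic function without poles. For $0\leq n\leq2$ the leading exponents $-n$ and $n+1$ lie in $[-2,3]$, so \emph{the corresponding eigenvalues of $\tau$ are pairwise distinct}.

The tangent space at $z_{0}$ to the manifold of solutions is $\mathcal T=\bigoplus_{n}\A_{n}\otimes U_{n}$. Let $\Gamma_{1}$ be the kernel of the action of $\Gamma$ on $\mathcal T$, and let $\overline\Gamma$ be the Zariski closure of its image. For a $\Gamma_{1}$-invariant holomorphic function $f$ on $\Omega$, the periods of $f\,dt$ define an element
\[
[f]\in\mathcal H=\operatorname{Hom}(\Gamma_{1},\CC).
\]
The map $f\,dt\mapsto[f]$ is $\Pi$-equivariant.

\subsection{Isotropy of the periods}
The next lemma is the form in which we use commutativity.

\begin{lemma}\label{lem:iso}
Let $z(\varepsilon)=z_{0}+\sum_{j\geq1}\varepsilon^{j}\zeta_{j}$ be a formal family of solutions in which $\zeta_{1},\dots,\zeta_{m-1}$ are $\Gamma_{1}$-invariant. Put $f=\sum_{0<j<m}\zeta_{j}\zeta_{m-j}$ and
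\[
\Delta_{n}=\sum_{i}\bigl[\ip{f}{v_{i}}w_{n}^{+}\bigr]\wedge\bigl[\ip{f}{v_{i}}w_{n}^{-}\bigr]\in\textstyle\bigwedge^{2}\mathcal H,
\]
where $(v_{i})$ is an orthonormal basis of $\A_{n}$. Then $\sum_{n\leq2}\Delta_{n}/(2n+1)=0$. If $f$ is an eigenvector of $\tau$, then $\Delta_{n}=0$ for each $n\leq2$.
\end{lemma}
\begin{proof}
Each $\gamma\in\Gamma_{1}$ acts as the exponential of a formal Hamiltonian vector field $X_{\gamma}$ that vanishes to second order. These fields commute by Theorem~\ref{thm:MR}, so the function $\omega(X_{\gamma},X_{\gamma'})$ is constant, hence zero. The series $X_{\gamma}(z(\varepsilon))$ and $\gamma z(\varepsilon)-z(\varepsilon)$ have the same leading term. Therefore the vectors $\gamma\zeta_{m}-\zeta_{m}\in\mathcal T$ span an isotropic subspace.

By conservation of energy their components in $\A_{3}\otimes U_{3}$ are multiples of $\dot z_{0}$, and do not contribute to $\omega$. Since $\ddot\zeta_{m}-\wp N\zeta_{m}=f$, variation of constants shows that the other coordinates are the periods of $\pm\ip{f}{v_{i}}w_{n}^{\pm}\,dt/(2n+1)$. This gives the relation. If $f$ is an eigenvector of $\tau$, each $\Delta_{n}$ lies in the exterior product of two eigenspaces of $\tau$, and different $n$ involve different eigenspaces.
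\end{proof}

\subsection{Vanishing periods are resonant}
Consider a product $P=\wp^{j}w_{1}\cdots w_{k}$ with $w_{i}\in U_{n_{i}}$, in which some factors may be required to coincide. The form $P\,dt$ depends linearly on an element of a $\Pi$-module $\mathcal V$, which is a tensor product of symmetric powers of the $U_{n}$ and a character. We write $\kappa$ for any of the sums $\kappa_{1}+\dots+\kappa_{k}$ with $\kappa_{i}\in\{-n_{i},n_{i}+1\}$.

\begin{lemma}[Resonance lemma]\label{lem:res}
Suppose that $\mathcal V$ has no one-dimensional composition factor and that $[P]=0$ for all choices of the factors. If $j=0$, then some $\kappa$ belongs to $\{5,11,17,\dots\}$. If $P=\wp^{2}w^{4}$, then some $\kappa$ belongs to $\{9,15,21,\dots\}$.
\end{lemma}
\begin{proof}
The obstruction to choosing a primitive $F$ of $P\,dt$ that depends linearly and $\Pi$-equivariantly on $\mathcal V$ lies in $H^{1}(\Pi/\Gamma_{1},\mathcal V^{*})$. The unipotent elements form a central subgroup $C$ of finite index in $\Gamma/\Gamma_{1}$. It acts trivially on every composition factor $E$ of $\mathcal V^{*}$, and $H^{1}(\Pi/\Gamma_{1},E)$ embeds in $\operatorname{Hom}(C,E^{\Gamma})$. Since $\Pi/\Gamma$ is abelian and $\dim E>1$, we have $E^{\Gamma}=0$. So $F$ exists. After polarization,
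\[
F=\sum_{\epsilon\in\{0,1\}^{k}}f_{\epsilon}\,w_{1}^{(\epsilon_{1})}\cdots w_{k}^{(\epsilon_{k})},\qquad w^{(0)}=w,\quad w^{(1)}=\dot w,
\]
where the $f_{\epsilon}$ are doubly periodic and holomorphic away from the poles of $\wp$.

Suppose that $\kappa+1-2j$ is never a positive multiple of $6$. For $w_{i}=w_{n_{i}}^{\pm}$ the function $F$ is an eigenvector of $\tau$ with the same eigenvalue as $t^{\kappa+1-2j}$. Its expansion therefore has no logarithm, and has a constant term only if $6$ divides $\kappa+1-2j$. Thus $F=O(t^{\kappa+1-2j})$ for all choices of signs. Solving for the coefficients gives $f_{\epsilon}=O(t^{|\epsilon|+1-2j})$.

If $j=0$, all $f_{\epsilon}$ vanish by Liouville's theorem, which is absurd. If $P=\wp^{2}w^{4}$, write $F=\sum_{i=0}^{4}f_{i}w^{4-i}\dot w^{i}$. Then $f_{4}=O(t)$, so $f_{4}=0$. The coefficients of $\dot w^{4}$, $w\dot w^{3}$, $w^{2}\dot w^{2}$, $w^{3}\dot w$ in $\dot F=P$ give successively $f_{3}=f_{2}=f_{1}=f_{0}=0$, again a contradiction.
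\end{proof}

\begin{remark}\label{rem:two}
Let $E\subset\mathcal V$ be an irreducible submodule of dimension two on which $\sigma$ has the eigenvalue $1$. Then the forms in $E$ have no periods. Indeed, neither generator acts by a scalar, so both fix a line. For the free product $\Pi$ this gives $\dim H^{1}(\Pi,E^{*})=2-1-1=0$.

To apply this, let $\xi$ be the multiplier of $\sigma$ at its fixed point, a primitive cube root of unity. Then $\sigma$ has the eigenvalues $1,\xi$ on every $U_{n}$, and it multiplies $\wp$ and $dt$ by $\xi$.
\end{remark}

\section{The polyhedral indices}\label{sec:fusion}

\subsection{Squares of eigenvectors}
We first apply Lemma~\ref{lem:iso} with $m=2$.

\begin{lemma}\label{lem:squares}
Let $n$ be polyhedral, $v\in\A_{n}$ and $\nu\leq2$. If $(v^{2})_{\nu}\neq0$, then $\nu=2-2n$ or $\nu=2n-3$.
\end{lemma}
\begin{proof}
Take $\zeta_{1}=vw$ with $w=w_{n}^{\pm}$. Since $(v^{2})_{\nu}$ is a nonzero real vector, $\Delta_{\nu}=0$ means that
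\[
[w^{2}w_{\nu}^{+}]\wedge[w^{2}w_{\nu}^{-}]=0 .
\]
The left side is a quartic form in $w\in U_{n}$. It vanishes on the $\Pi$-orbits of the lines $\CC w_{n}^{\pm}$, which together contain at least six lines, so it vanishes identically. Hence the linear map $\Phi_{w}:U_{\nu}\to\mathcal H$, $w'\mapsto[w^{2}w']$, has a kernel for every $w$.

The module $S^{2}U_{n}$ is irreducible of dimension three, so neither it nor $S^{2}U_{n}\otimes U_{\nu}$ has a one-dimensional composition factor. If all $\Phi_{w}$ vanish, Lemma~\ref{lem:res} gives $2n+\nu+3=5$ or $2n+2-\nu=5$, as required. Otherwise $w\mapsto\ker\Phi_{w}$ defines a $\Pi$-equivariant map $\PP U_{n}\to\PP U_{\nu}$ of degree at most two.

The degree is not two, since the two critical points would form an invariant pair. If it is one, we may identify $U_{\nu}$ with $U_{n}$ up to a character, and this character is trivial on $\sigma$ because the eigenvalues of $\sigma$ agree. The periods then vanish on the summand $S^{3}U_{n}$ of $S^{2}U_{n}\otimes U_{n}$. On the forms in the complementary two-dimensional summand, $\sigma$ has the eigenvalues $\xi^{2}$ and $1$. By Remark~\ref{rem:two} all $\Phi_{w}$ vanish, contrary to our assumption.

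If the map is constant, its value is an invariant line. So either $\nu=2$ and $[\wp w^{2}]=0$ for all $w$, or $\nu=0$ and $[w^{2}]=0$ for all $w$. The first is impossible, because $\wp w_{n}^{+}w_{n}^{-}dt$ has residue $1$ and a power of $\tau$ lies in $\Gamma_{1}$. In the second case Lemma~\ref{lem:res} gives $2n+2=5$, so $\nu=2n-3$.
\end{proof}

\subsection{A quartic obstruction}
At the next order all contributions turn out to have the same sign, with one exception.

\begin{lemma}\label{lem:exotic}
The icosahedral indices and the index $\frac14$ do not occur. If $\frac74$ occurs, then so does $\frac12$.
\end{lemma}
\begin{proof}
Suppose otherwise, let $n$ be the offending index, and let $v\in\A_{n}$ be a unit vector. By Lemma~\ref{lem:squares}, $v^{2}$ has components only in $\A_{3}$ and, if $n=\frac14$, in $\A_{2-2n}$. The component in $\A_{3}$ is not zero. For $w\in U_{n}$ put
\[
q_{3}=\frac{2}{3N_{n}}\bigl(\wp\dot w^{2}+\tfrac12\dot\wp w\dot w-N_{n}\wp^{2}w^{2}\bigr),\qquad
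q_{2-2n}=\frac{\wp\dot w^{2}-n\dot\wp w\dot w+n^{2}\wp^{2}w^{2}}{n^{2}(n-1)} .
\]
Differentiating twice, one checks that $\ddot q_{\nu}-N_{\nu}\wp q_{\nu}=w^{2}$ in both cases. The derivatives of $\dot\wp w^{4}$ and $\wp w^{3}\dot w$ have no periods, so
\[
[\dot\wp w^{3}\dot w]=-\tfrac32[\wp^{2}w^{4}],\qquad [\wp w^{2}\dot w^{2}]=\bigl(\tfrac12-\tfrac13N_{n}\bigr)[\wp^{2}w^{4}].
\]
It follows that $[q_{\nu}w^{2}]=-C_{\nu}[\wp^{2}w^{4}]$, where
\[
C_{3}=\frac{3+16N_{n}}{18N_{n}},\qquad C_{2-2n}=\frac{(n+1)(4n+3)}{6n^{2}(1-n)} .
\]
The constants that actually occur are positive. By Green's formula the polarized class $[q_{\nu}(w_{1},w_{2})w_{3}w_{4}]$ is symmetric in the two pairs. Hence also $[q_{\nu}ww']=-C_{\nu}[\wp^{2}w^{3}w']$ for $w'\in U_{n}$.

Now take $w=w_{n}^{+}$, $\zeta_{1}=vw$ and $\zeta_{2}=\sum_{\nu}(v^{2})_{\nu}q_{\nu}$, and apply Lemma~\ref{lem:iso} with $m=3$. Here $f=2\zeta_{1}\zeta_{2}$ is an eigenvector of $\tau$. For $v'\in\A_{n}$,
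\[
[\ip{f}{v'}w']=-2\sum_{\nu}C_{\nu}\ip{(v^{2})_{\nu}}{vv'}\,[\wp^{2}w^{3}w'] .
\]
The coefficient is real, and it is nonzero for $v'=v$. So $\Delta_{n}=0$ says that $[\wp^{2}w^{4}]$ and $[\wp^{2}w^{3}w_{n}^{-}]$ are linearly dependent. They belong to different eigenvalues of $\tau$, so one of them vanishes.

We claim that the period map vanishes on all of $S^{4}U_{n}$. In the icosahedral case this module is irreducible, and the claim follows. In the octahedral case it is the sum of irreducible modules $E_{2}$ and $E_{3}$ of dimensions two and three. Here $E_{2}$ is spanned by $(w_{n}^{+}w_{n}^{-})^{2}$ and $(w_{n}^{+})^{4}+C(w_{n}^{-})^{4}$ for some $C\neq0$. The kernel of the period map is not contained in $E_{2}$, so it contains $E_{3}$. The eigenvalues of $\sigma$ on the forms $\wp^{2}w^{4}dt$ are $1,1,\xi,\xi,\xi^{2}$, and those on $E_{3}$ are distinct. Hence Remark~\ref{rem:two} applies to $E_{2}$, and the claim follows again.

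By Lemma~\ref{lem:res} we must have $4n+4=9$, which is not the case.
\end{proof}

\subsection{Even subalgebras}
All indices now lie in $\frac14\Z$.

\begin{lemma}\label{lem:even}
Let $d\in\{1,2\}$, and suppose that all indices lie in $\frac1{2d}\Z$. Then the sum of the spaces $\A_{n}$ with $n\in\frac1d\Z$ is a subalgebra.
\end{lemma}
\begin{proof}
Call the indices in $\frac1d\Z$ even and the others odd. The element $\tau^{6d}\in\Gamma$ acts on $U_{n}$ as $1$ for even $n$ and as $-1$ for odd $n$. Moreover, $\overline\Gamma$ has a subgroup $G$ that acts by scalars on the even $U_{n}$ and irreducibly on each odd one. For $d=2$ take the image of the commutator subgroup of $\Gamma$. For $d=1$ take the group generated by the semisimple parts of the cubes of elements of $\Gamma$.

Let $v_{i}\in\A_{n_{i}}$ with $n_{1},n_{2}\leq2$ even, and suppose that $(v_{1}v_{2})_{\nu}\neq0$ for an odd $\nu$. We first treat $v_{1}=v_{2}$, and then $n_{1}\neq n_{2}$. Use $\zeta_{1}=v_{1}w_{1}+v_{2}w_{2}$, where $w_{1}=w_{2}=w_{n_{1}}^{+}$ in the first case, and $w_{i}=w_{n_{i}}^{\pm}$ with arbitrary signs in the second. The odd part of $f=\zeta_{1}^{2}$ is a multiple of the odd part of $(v_{1}v_{2})w_{1}w_{2}$; in the second case this uses the result of the first.

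In the relation of Lemma~\ref{lem:iso}, the action of $\tau^{6d}$ separates the odd terms from the even ones, and then $\tau$ separates the odd terms from each other. So $[w_{1}w_{2}w']=0$ for some nonzero $w'\in U_{\nu}$. Applying $G$, we get this for all $w'$. In the first case the $\Gamma$-orbit of $\CC w_{n_{1}}^{+}$ contains three lines, whose squares span $S^{2}U_{n_{1}}$. Thus in both cases the period map vanishes on the whole module $\mathcal V$.

Since $\tau^{6d}\in\Gamma$ acts on $\mathcal V$ as $-1$, there is no one-dimensional composition factor. But no $\kappa$ is an integer, which contradicts Lemma~\ref{lem:res}.
\end{proof}

\section{Resonances and the idempotent manifold}\label{sec:nolog}

From here until Subsection~\ref{ssec:end} we assume that all indices lie in $\frac12\Z$. By Lemmas~\ref{lem:squares} and \ref{lem:even}, the algebra is then graded by the parity of $2n$. We reserve a letter for the elements of each eigenspace. The same letter denotes the coefficient of $w_{n}^{-}$ in a vector of $\mathcal T$, and the starred letter denotes the coefficient of $w_{n}^{+}$. These coordinates are given their Kovalevskaya exponents as weights.
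\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{lccccc}
\hline
index $n$ & $2$ & $\frac32$ & $1$ & $\frac12$ & $0$\\
letter & $c$ & $y$ & $b$ & $u$ & $a$\\
weight $2-n$ of the letter & $0$ & $\frac12$ & $1$ & $\frac32$ & $2$\\
weight $3+n$ of the starred letter & $5$ & $\frac92$ & $4$ & $\frac72$ & $3$\\
\hline
\end{tabular}
\end{center}
They are coordinates on $\mathcal T'=\bigoplus_{n\leq2}\A_{n}\otimes U_{n}$, and each letter is conjugate, up to a factor, to the starred one. So the symplectic form has weight $5$.

\subsection{The idea of the proof}
We expand the solutions near $z_{0}$ at the pole. If a logarithm appears, then its lowest-order coefficient is the Hamiltonian field of a real polynomial $R$ made of resonant monomials, that is, monomials of weight $5$. There are few of these. Moreover $R$ commutes with its images under the monodromy. We show that this forces the squared length of each partial gradient of $R$ to vanish.

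\begin{theorem}\label{thm:nolog}
There is a formal family of solutions $z_{0}+\sum_{j\geq1}\zeta_{j}(\theta)$, $\theta\in\mathcal T'$, with $\zeta_{1}=\theta$ and $\zeta_{j}$ homogeneous of degree $j$ in $\theta$, in which the coefficient of every monomial of weight $\rho$ belongs to $t^{\rho-2}\A[[t^{6}]]$.
\end{theorem}
\begin{proof}
\emph{Step 1: the polynomial $R$.} Suppose that $\zeta_{1},\dots,\zeta_{m-1}$ have the required form, where $m\geq2$. Solve the equation for $\zeta_{m}$ by the method of Frobenius, setting all free coefficients equal to zero. The result is a series of the required form plus $X(\theta)\log t$. Here $X:\mathcal T'\to\mathcal T$ is a real polynomial map of degree $m$. All weights on $\mathcal T'$ lie in $[0,5]$, so a coordinate of $X$ of weight $\rho$ in $\mathcal T'$ contains only monomials of weight $\rho$. Suppose that $X\neq0$.

The element $\gamma=\tau^{12}$ belongs to $\Gamma_{1}$, and to lowest order it changes our family by $4\pi iX(\theta)$. It commutes with the vector fields $z\mapsto\dot z$ and $z\mapsto t\dot z+2z$ on the manifold of solutions, whose values at $z_{0}$ span $\A_{3}\otimes U_{3}$. So the lowest-order part of $\log\gamma$ is invariant under translations along $\A_{3}\otimes U_{3}$. Its Hamiltonian has degree at least three, and is therefore a function on $\mathcal T'$. It follows that $X$ is the Hamiltonian field of a real homogeneous polynomial $R$ on $\mathcal T'$, of degree $m+1\geq3$ and of weight $5$.

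By Theorem~\ref{thm:MR}, $R$ is invariant under the unipotent elements of the image of $\Gamma$. Since $\gamma$ also commutes with its conjugates,
\begin{equation}\label{eq:RR}
\{R,R\circ g\}=0\qquad\text{for all }g\in\overline\Gamma .
\end{equation}

\emph{Step 2: the unipotent directions.} The polynomial $R$ is killed by a combination of $\ip{a^{*}}{\partial_{a}}$ and $\ip{c^{*}}{\partial_{c}}$ with nonzero coefficients. These operators raise weights by $1$ and by $5$, so each of them kills $R$.

Write $R=\ip{c^{*}}{r(c)}+R'$ with $R'$ free of $c^{*}$. Then $\partial_{c}R'=0$, and $r$ is a Killing field. So $r$ has degree at most one, and it vanishes because $\deg R\geq3$. A monomial of weight $5$ that is free of $c$ and contains both $a$ and $a^{*}$, or contains $y^{*}$, is quadratic. Such monomials therefore do not occur, and it follows that $\partial_{a}R=0$. The variable $b^{*}$ can occur only in terms $b^{*}y^{2}$. These require $m=2$ and are proportional to $\ip{b^{*}}{y^{2}}$, which vanishes by Lemma~\ref{lem:squares}. Hence $R$ depends only on $y$, $b$, $u$, $u^{*}$ and $a^{*}$.

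\emph{Step 3: the variable $b$.} Taking the semisimple part of the fourth power of a suitable element of $\Gamma$, we find $g\in\overline\Gamma$ that has order three on $U_{1}$ and acts trivially on the other $U_{n}$. It moves the line $\CC w_{1}^{+}$, so $b$ and $b'=b\circ g$ are independent variables. The bracket in \eqref{eq:RR} is a nonzero multiple of $\ip{\partial_{b}R(b)}{\partial_{b}R(b')}$, plus the bracket of $R(b)$ and $R(b')$ in the other variables. For $b'=b$ the latter vanishes. So $|\partial_{b}R|^{2}=0$, and $R$ does not depend on $b$.

\emph{Step 4: the variable $u^{*}$.} It can now occur only in terms $u^{*}y^{3}$, which require $m=3$. There is then no logarithm in degree two, and the resonance $\frac12+\frac32=2$ gives $(yu)_{0}=0$ for all $y$ and $u$. Hence $(ya)_{1/2}=0$. By Lemma~\ref{lem:squares}, the leading coefficient of the part of $\zeta_{2}$ that is quadratic in $y$ lies in $\R e\oplus\A_{0}$. The terms in question come from the component in $\A_{1/2}$ of the product of $y$ with this coefficient, so they vanish.

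\emph{Step 5: the variables $y$ and $u$.} The polynomial $R(y,u,a^{*})$ is at most linear in $a^{*}$. Let $R_{1}$ be its part of highest degree in $a^{*}$. It has weight $2$ or $5$ in $(y,u)$. Choose $g\in\Gamma$ that is not a scalar on $U_{1/2}$ or on $U_{3/2}$. In a tetrahedral group an involution does not fix a fixed point of an element of order three. So $y$, $u$, $y'=y\circ g$ and $u'=u\circ g$ are independent variables, while $a^{*}\circ g=a^{*}$. Now \eqref{eq:RR} gives
\[
C\,\ip{\partial_{y}R_{1}(y,u)}{\partial_{y}R_{1}(y',u')}+C'\,\ip{\partial_{u}R_{1}(y,u)}{\partial_{u}R_{1}(y',u')}=0,\qquad CC'\neq0 .
\]
The two terms have different weights in $(y,u)$, so each vanishes. Putting $(y',u')=(y,u)$ and using that $R_{1}$ is real, we get $R_{1}=0$. This contradiction shows that $X=0$, and completes the induction.
\end{proof}

\subsection{The idempotent manifold}
Keeping only the coefficient of $t^{\rho-2}$ for each monomial, we obtain a formal family of solutions near $6e/t^{2}$. It has two consequences.

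\begin{lemma}\label{lem:manifold}
The connected component $\mathcal M$ of the set of idempotents that contains $e$ is a compact real analytic manifold. It consists of maximal idempotents, all with the same indices, and $T_{e}\mathcal M=\A_{2}$.
\end{lemma}
\begin{proof}
The kernel of the linearization of $z^{2}=z$ at $e$ is $\A_{2}$. As in \cite{FT}, the implicit function theorem solves the components of this equation orthogonal to $\A_{2}$, and leaves an analytic equation on $\A_{2}$. The part of weight zero of the family above is $6/t^{2}$ times a formal idempotent whose component in $\A_{2}$ is $c/6$. So the remaining equation holds to infinite order, hence identically.

Thus the idempotents near $e$ form a manifold with tangent space $\A_{2}$. They are critical points of $V-\frac12|z|^{2}$ with critical value $-\frac16|z|^{2}$, so they have norm one and are maximal. Their indices vary continuously in a finite set, so they are constant. The argument can therefore be repeated at every point of $\mathcal M$.
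\end{proof}

Next put $c=0$ and collect the monomials of weight $\rho$ into $z_{\rho}t^{\rho-2}$. We find that the recursion
\begin{equation}\label{eq:rec}
\bigl((\rho-2)(\rho-3)-N\bigr)z_{\rho}=\sum_{0<\rho'<\rho}z_{\rho'}z_{\rho-\rho'},\qquad \rho=\tfrac12,\,1,\,\tfrac32,\,\dots,\,5,
\end{equation}
is solvable whatever components of the $z_{\rho}$ are prescribed in the kernels of the operators on the left. Kernel components that are not mentioned below are taken to be zero.

\section{Reconstruction of the algebra}\label{sec:alg}

\subsection{Fusion rules}
We name a component of the trilinear form $\ip{v_{1}v_{2}}{v_{3}}$ on $e^{\perp}$ by three letters. In degree two, Theorem~\ref{thm:nolog} says that a component vanishes if exponents of the three spaces can be chosen with sum $5$. This removes the types $vvc$, where $v$ is any of the five letters, and the types
\[
\begin{array}{lll}
aab\ \ (2+2+1),&\quad abb\ \ (3+1+1),&\quad uua\ \ (\frac32+\frac32+2),\\[3pt]
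uya\ \ (\frac32+\frac12+3),&\quad uyb\ \ (\frac72+\frac12+1),&\quad yyb\ \ (\frac12+\frac12+4).
\end{array}
\]
In view of the grading, the only types left are
\begin{equation}\label{eq:types}
aaa,\quad acc,\quad abc,\quad yya,\quad uub,\quad uyc,\quad bbb,\quad bcc .
\end{equation}

The rule $\ip{v^{2}}{c}=0$, for $v\in\A_{n}$, holds at every point of $\mathcal M$, so we may differentiate it. If $e$ moves with velocity $c$, an eigenvector $v\in\A_{n}$ can be moved with velocity $12\sum_{\nu\neq n}(cv)_{\nu}/(N_{n}-N_{\nu})$. Applying this to $v$ and to $c$, we get
\begin{equation}\label{eq:der}
2\sum_{\nu\neq n}\frac{|(cv)_{\nu}|^{2}}{N_{n}-N_{\nu}}+\sum_{\nu\neq2}\frac{\ip{v^{2}}{(c^{2})_{\nu}}}{6-N_{\nu}}=0,\qquad v\in\A_{n},\quad n\leq2 .
\end{equation}

\begin{lemma}\label{lem:bbb}
The components $bbb$ and $bcc$ vanish.
\end{lemma}
\begin{proof}
In \eqref{eq:rec} take $z_{1}=b$, and put $T=(b^{2})_{1}$. Then $-Nz_{2}=b^{2}$, so $z_{2}=-\frac1{72}|b|^{2}e-\frac12T$, and $-Nz_{3}=2bz_{2}$. Solvability for $\rho=4$ gives $2\ip{b^{2}}{z_{3}}+\ip{b}{z_{2}^{2}}=0$. Since $\ip{b^{2}}{z_{3}}=-\ip{z_{2}}{Nz_{3}}=2\ip{b}{z_{2}^{2}}$, this means $\ip{b}{z_{2}^{2}}=0$, that is,
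\[
\ip{b}{T^{2}}=-\tfrac1{108}|b|^{2}\ip{b}{T}.
\]
So the restriction of $V$ to $\A_{1}$ has a radial $\infty$-Laplacian in the sense of \cite{FT}, with a negative constant, and it vanishes by the argument given there. Indeed, at a maximum point on the unit sphere of $\A_{1}$ we have $T=kb$ with $k^{3}=-k/108$, so $k=0$. For later use we record that the recursion now gives
\begin{equation}\label{eq:zb}
z_{1}=b,\qquad z_{2}=-\frac{|b|^{2}}{72}\,e,\qquad z_{3}=\frac{|b|^{2}}{432}\,b,\qquad z_{4}=-\frac{|b|^{4}}{10368}\,e .
\end{equation}

Add $a\in\A_{0}$ to $z_{3}$. Since $ba\in\A_{2}$, this adds $-\frac12ba$ to $z_{4}$, and solvability for $\rho=5$ gives $(b(ba))_{2}=0$. On the other hand, \eqref{eq:der} with $v=b$ reads
\[
|(cb)_{0}|^{2}=\tfrac12|(cb)_{2}|^{2}+\tfrac1{72}|b|^{2}|c|^{2}.
\]
For $b\neq0$ the map $c\mapsto(cb)_{0}$ is thus injective, so its adjoint $a\mapsto ba$ maps $\A_{0}$ onto $\A_{2}$. Hence $(bc)_{2}=0$ for all $c$.
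\end{proof}

\begin{lemma}\label{lem:circle}
Let $c\in\A_{2}$ with $|c|^{2}=2$. Then $c^{2}=e+f$, where $f\in\A_{0}$ is an idempotent of norm one and $fc=\frac12c$. Thus $e,c,f$ span a subalgebra isomorphic to $\Herm_{2}\R$.
\end{lemma}
\begin{proof}
By the fusion rules $c^{2}=e+f$ with $f\in\A_{0}$, and \eqref{eq:der} with $v=c$ gives $|f|=1$. With $v=f$ it gives
\[
\ip{f^{2}}{f}=2|(cf)_{2}|^{2}+6|(cf)_{1}|^{2}.
\]
The left side is at most $1$, by the normalization of $V$. The right side is at least $1$, because $\ip{cf}{c}=1$. Equality in both estimates means that $f^{2}=f$ and $cf=\frac12c$.
\end{proof}

\subsection{Integer indices}\label{ssec:int}
In this case only the types $aaa$, $acc$ and $abc$ remain.

\begin{theorem}\label{thm:jordan}
If all indices are integers, then $e$ lies in an ideal on which $V$ is some $V_{J,M}$.
\end{theorem}
\begin{proof}
In the notation of Lemma~\ref{lem:circle}, the circle $e(s)=e\cos^{2}s+c\cos s\sin s+f\sin^{2}s$ lies in $\mathcal M$. Its acceleration is a combination of $e(s)$ and $e+f-e(s)$, which have the indices $3$ and $0$ at $e(s)$. So it is a geodesic of $\mathcal M$, and every geodesic is of this form. Since $\mathcal M$ is compact and connected, any two of its points lie on such a circle.

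It follows that the linear span $J$ of $\mathcal M$ is a subalgebra, and that $\R e\oplus\A_{2}\subset J\subset\R e\oplus\A_{2}\oplus\A_{0}$. The same holds at every point of $\mathcal M$.

Consider the operators $L(x)$ on $J$. By the fusion rules, the map $s_{e}=1-8L(e)+8L(e)^{2}$, which is $-1$ on $\A_{2}$ and $1$ on its complement, is an automorphism. Differentiating in the direction $c$, we get the derivation $s_{e}'s_{e}=8[L(c),L(e)]$. For $a\in J\cap\A_{0}$ the operator $L(a)$ commutes with $L(e)$. Hence $[L(x),L(e)]$ is a derivation for all $x\in J$. Since $\mathcal M$ spans $J$, every $D=[L(x),L(x')]$ is a derivation. It is skew-symmetric, so $\ip{Dz}{z^{2}}=0$, that is,
\[
\ip{x'z}{xz^{2}}=\ip{xz}{x'z^{2}}\qquad\text{for all }x,x',z\in J .
\]
This is the Jordan identity $[L(z),L(z^{2})]=0$. So $J$ is a Euclidean Jordan algebra. It is spanned by a connected set of primitive idempotents of norm one, hence it is simple and its metric is the trace form.

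Put $\varrho(x)=6L(x)|_{J^{\perp}}$ for $x\in J$. Then $\varrho(e)$ is the orthogonal projection onto $\A_{1}$. So the quadratic map $x\mapsto\varrho(x)^{2}-\varrho(x^{2})$ vanishes on $\mathcal M$. On the span of $e,c,f$ it is therefore the determinant times a constant operator. Evaluating at $e+f$, we see that this operator is $\varrho(e)\varrho(f)+\varrho(f)\varrho(e)$. It vanishes because $f\A_{1}\subset\A_{2}\cap J^{\perp}=0$. Thus $\varrho$ preserves the product of any two points of $\mathcal M$, and it is a Jordan homomorphism.

Let $M$ be the image of $\varrho(1)$. It is spanned by the spaces $\A_{1}$ at the points of $\mathcal M$. For $b\in\A_{1}$ and $v,v'\in J^{\perp}\subset\A_{0}\oplus\A_{1}$ the fusion rules give $\ip{b}{vv'}=0$. Hence $J\oplus M$ is an ideal, and $V$ is given on it by \eqref{eq:V}.
\end{proof}

\subsection{Half-integer indices}
Here the idempotent turns out to be isolated, and the Jordan algebra is found inside $\A_{0}$.

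\begin{lemma}\label{lem:half}
Suppose that $\A_{1/2}\oplus\A_{3/2}\neq0$. Then $\A_{1}=\A_{2}=0$, and $a^{2}y=a(ay)$ for all $a$ and $y$.
\end{lemma}
\begin{proof}
Let $b\neq0$. We linearize \eqref{eq:rec} at the solution \eqref{eq:zb}. With $z_{3/2}=u$ we get $z_{5/2}=-2bu$, and solvability for $\rho=\frac72$ gives
\[
4b(bu)+\tfrac1{576}|b|^{2}u=0 .
\]
Pairing with $u$ shows that $u=0$. With $z_{1/2}=y$ we have $by=0$, so $z_{3/2}=z_{7/2}=0$ and $z_{5/2}=-\frac12z_{2}y$. Solvability for $\rho=\frac92$ gives
\begin{equation}\label{eq:z4}
2z_{4}y=z_{2}(z_{2}y).
\end{equation}
The left side is a negative multiple of $y$ and the right side is a positive one, so $y=0$. This contradicts the hypothesis. Hence $\A_{1}=0$.

The solution with $z_{2}=a$ has $z_{1}=z_{3}=0$ and $z_{4}=\frac12a^{2}$. Its linearization leads to \eqref{eq:z4} in the same way, and so $a^{2}y=a(ay)$.

Suppose that there is $c$ with $|c|^{2}=2$. Then \eqref{eq:der} with $v=u$ reads $-\frac23|cu|^{2}-\frac1{96}|u|^{2}=0$, so $\A_{1/2}=0$. Hence $cy=0$, and \eqref{eq:der} with $v=y$ shows that the idempotent $f$ of Lemma~\ref{lem:circle} acts on $\A_{3/2}$ as $\frac5{16}$. Since $fy=f(fy)$, we get $\A_{3/2}=0$, a contradiction.
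\end{proof}

\begin{theorem}\label{thm:second}
If $\A_{1/2}\oplus\A_{3/2}\neq0$, then $e$ lies in an ideal on which $4\sqrt2\,V$ is some $W_{J,l}$.
\end{theorem}
\begin{proof}
By \eqref{eq:types} and Lemma~\ref{lem:half}, only the types $aaa$ and $yya$ remain. Put $l=\dim\A_{1/2}$ and $Y=\A_{3/2}$. The map $\varrho(a)=L(a)|_{Y}$ is a homomorphism from the subalgebra $\A_{0}$ to the Jordan algebra $\Sym Y$. Its kernel is an ideal of $\A$. The complement $J'$ of the kernel in $\A_{0}$ is therefore a special Euclidean Jordan algebra, and $\R e\oplus Y\oplus J'\oplus\A_{1/2}$ is an ideal. If $Y=0$ we obtain $W_{\R,l}$, so let $Y\neq0$.

Take a unit vector $y$ as $z_{1/2}$ in \eqref{eq:rec}, and put $q=(y^{2})_{0}\in J'$. Then
\[
z_{1}=\tfrac12q-\tfrac1{32}e,\qquad z_{3/2}=-\tfrac13qy+\tfrac5{768}y .
\]
Since $\varrho$ is a homomorphism, $(y(qy))_{0}=q^{2}$. Solvability for $\rho=2$ now gives
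\[
0=(z_{1}^{2}+2yz_{3/2})_{0}=-\tfrac5{12}q^{2}+\tfrac5{384}q .
\]
So $f_{y}=32q$ is an idempotent. It is not zero. Otherwise $e$ and $y$ would span a subalgebra with a complex idempotent of the form $\frac85e+sy$. There $12L$ has the eigenvalues $12$ and $\frac{66}5$, and $(2n+1)^{2}=\frac{269}5$ contradicts Theorem~\ref{thm:MR}(ii).

The idempotents $f_{y}$ depend analytically on the line $\R y$, so they form a connected set and have the same norm. Let $f\in J'$ be a primitive idempotent, and choose a unit vector $y$ with $fy=y$. For $a\in J'$ we have $\varrho(f)\varrho(a)\varrho(f)=|f|^{-2}\ip{a}{f}\varrho(f)$, so $q=f/|f|^{2}$. Hence $|f|^{2}=32$ and $f_{y}=f$. It follows that $J'$ is simple, that its metric is $32\tr a^{2}$, that the module $Y$ is unital, and that \emph{every $f_{y}$ is primitive}.

If $J'$ has rank one, we take for $J$ the spin factor $\R e\oplus Y\oplus J'$. Suppose that $J'$ has rank $r\geq2$. Let $f_{1},f_{2}$ be orthogonal primitive idempotents, let $Y_{i}=f_{i}Y$, and let $J_{12}'$ be the off-diagonal Peirce space, of dimension $d$. For $0\neq y_{1}\in Y_{1}$ the map $J_{12}'\to Y_{2}$, $a\mapsto ay_{1}$, is injective, because $a^{2}$ is a positive multiple of $f_{1}+f_{2}$ when $a\neq0$. It is also surjective. Indeed, if $0\neq y_{2}\in Y_{2}$ were orthogonal to its image, then $((y_{1}+y_{2})^{2})_{0}$ would be a positive combination of $f_{1}$ and $f_{2}$, which has rank two. Hence $\dim Y=rd$.

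For $r=2$ we thus have $d+1$ anticommuting symmetric involutions on $\R^{2d}$. By Hurwitz's theorem, $(J',Y)\cong(\Herm_{2}\FF,\FF^{2})$ with $\FF=\R,\CC,\HH$ or $\OO$. For $r\geq3$ the special algebra $J'$ is $\Herm_{r}\FF$ with $\FF=\R,\CC$ or $\HH$, and its modules are sums of copies of $\FF^{r}$ \cite{Jacobson}. So $Y=\FF^{r}$. In these cases we take $J=\Herm_{r+1}\FF$.

In all cases $J=\R e\oplus Y\oplus J'$ as a vector space, and $\ip{\varrho(Z)y}{y}=2\tr(Z\circ y^{2})$, the right side being computed in $J$. On our ideal
\[
V=\tfrac13x^{3}+\tfrac5{16}x|y|^{2}+\tfrac1{16}x|u|^{2}+\ip{\varrho(a)y}{y}+\tfrac{32}3\tr a^{3}.
\]
The substitution $Z=4\sqrt2\,a$ turns the metric of $J'$ into the trace form, and $4\sqrt2\,V$ into \eqref{eq:W}.
\end{proof}

\subsection{Proof of Theorem~\ref{mthm:B}}\label{ssec:end}
It remains to remove the assumption that all indices lie in $\frac12\Z$. By Lemma~\ref{lem:exotic}, the only other possibility is that both $\frac74$ and $\frac12$ occur. Then $\A'=\A_{7/4}^{\perp}$ is a subalgebra by Lemma~\ref{lem:even}, and $e$ is a maximal idempotent of it. By Lemma~\ref{lem:half} applied to $\A'$, a unit vector $u\in\A_{1/2}$ satisfies $u^{2}=\frac1{16}e$. So $e'=8e+i\sqrt{896}\,u$ is an idempotent. On the invariant subspace $\A_{7/4}$ we have
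\[
12L(e')=\tfrac{77}2+12i\sqrt{896}\,L(u),
\]
with $L(u)$ real and symmetric. An eigenvalue of this operator is either not real, or equal to $\frac{77}2$, which gives $(2n+1)^{2}=155$. Both contradict Theorem~\ref{thm:MR}(ii).

Theorem~\ref{mthm:B} now follows from Lemmas~\ref{lem:manifold} and \ref{lem:half} and Theorems~\ref{thm:jordan} and \ref{thm:second}. For the Morse--Bott property, note that the Hessian of $V$ on the sphere at $e$ is $2L(e)-1$, whose kernel is $\A_{2}$. \qed

\medskip
The orthogonal complement of the ideal in Theorem~\ref{mthm:B}(iii) is again a subalgebra of the algebra of an integrable potential. Induction on the dimension therefore proves that (i) implies (iii) in Theorem~\ref{mthm:A}.

\section{Integrability of the first family}\label{sec:V}

Call a solution \emph{isotropic} if $\omega$ vanishes on the Zariski closure of its phase curve. By a theorem of Bonnet \cite{Bonnet}, a polynomial vector field has rational first integrals whose common level set through a very general point has the same closure as the trajectory of this point. Here \emph{very general} means outside a countable union of proper subvarieties. So a potential is integrable with rational first integrals as soon as the initial points of the isotropic solutions are not contained in such a union. In particular it suffices that all real solutions, or all very general ones, be isotropic. This spares us the task of counting independent integrals.

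We shall also use an elementary observation. If a rational map sends one holomorphic curve onto another, it is dominant between their Zariski closures. A $2$-form therefore vanishes on the second closure if and only if its pull-back vanishes on the first. In this section and the next, juxtaposition of matrices denotes the ordinary matrix product.

\begin{theorem}\label{thm:V}
If $J$ is not the Albert algebra, every complex solution for $V_{J,M}$ is isotropic. If $J$ is the Albert algebra, every real solution is isotropic.
\end{theorem}
\begin{proof}
The Albert algebra has no nonzero modules, and by the Shirshov--Cohn theorem \cite{Jacobson} the initial position and velocity of a real solution generate a special subalgebra. This is a sum of simple ones, so the second statement follows from the first. For the first we may assume $M\neq0$, since $b=0$ is an invariant subspace.

\emph{Step 1: the Lax pair.} Identify $J$ with $\varrho(J)$, put $U=\frac13X$, and let $\tr$ now be the trace of matrices. After rescaling $b$ and multiplying $\omega$ by a constant, we have
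\[
\ddot U=3U^{2}+8Q,\qquad \ddot b=Ub,\qquad \omega=\tfrac1{16}\tr d\dot U\wedge dU+\omega_{M},\qquad \omega_{M}=\sum d\dot b_{i}\wedge db_{i},
\]
where $Q$ is the orthogonal projection of $bb^{T}$ onto $J$. The block matrices $\left(\begin{smallmatrix}A+D&B\\C&-A+D\end{smallmatrix}\right)$, with $A,B,C\in J$ and $D$ in the span of $[J,J]$, form a Lie subalgebra $\mathfrak g$ of $\mathfrak{sp}(M\oplus M)$. It is stable under transposition, so the trace form is nondegenerate on it. We now complexify. Let $\psi$ be the column $(b,\dot b)$, and let $\mu$ be the projection of $\psi\,(\dot b^{T},-b^{T})$ onto $\mathfrak g$. Put
\[
\mathcal B=\begin{pmatrix}0&1\\ \lambda+U&0\end{pmatrix},\qquad
\Lax=\begin{pmatrix}\frac14\dot U&\lambda-\frac12U\\[2pt] \lambda^{2}+\frac12\lambda U+\frac14U^{2}+Q&-\frac14\dot U\end{pmatrix}+\frac{\mu}{\lambda}.
\]
We have $\dot\psi=\mathcal B(0)\psi$, $\dot\mu=[\mathcal B(0),\mu]$, $\mu_{12}=-Q$ and $\mu_{11}-\mu_{22}=\dot Q$. From this one checks that $\dot\Lax=[\mathcal B,\Lax]$.

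Give $\lambda$ the degree $2$, the upper right block the degree $1$ and the lower left block the degree $-1$. With
\[
\Lambda=\begin{pmatrix}0&1\\ \lambda&0\end{pmatrix},\qquad \Lambda'=\begin{pmatrix}0&-1\\ \lambda&0\end{pmatrix},\qquad h=\begin{pmatrix}1&0\\0&-1\end{pmatrix},
\]
we have $\Lax=\lambda\Lambda+\frac12U\Lambda'+\frac14\dot Uh$ up to terms of negative degree. In particular $\dot\Lax=[\mathcal B-\Lax/\lambda,\Lax]$, where $\mathcal B-\Lax/\lambda$ has negative degree.

\emph{Step 2: tangent vectors to the closure.} Along a solution, each jet of $\Lax$ at a finite point $\lambda_{0}$ stays in one orbit of an algebraic group of jets. For $\lambda_{0}=0$ this holds for the pair $(\Lax,\psi)$. At infinity it holds for the unipotent group generated by the elements of negative degree. Orbits are locally closed. So at a point of the trajectory where its closure is smooth, every tangent vector $\delta$ to the closure is tangent to all these orbits. Passing to the limit in the order of the jets, we get
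\[
\delta\Lax=[Y,\Lax]
\]
at each $\lambda_{0}\in\CC$, with $Y\in\mathfrak g[[\lambda-\lambda_{0}]]$, and with $\delta\psi=Y(0)\psi$ if $\lambda_{0}=0$. At infinity we get the same equation with a formal series $Y$ of negative degree.

For two such vectors put $\phi(\lambda)=\tr\Lax[Y_{1},Y_{2}]=\tr(\delta_{2}\Lax\cdot Y_{1})$. This does not depend on the choice of the $Y_{i}$, which can be taken rational in $\lambda$. So $\phi$ is a single rational function, and its poles can only be at $0$ and $\infty$. The coefficient of $\lambda^{-1}$ in $\phi$, computed at $0$, is
\[
\tr\mu[Y_{1}(0),Y_{2}(0)]=-2\,\omega_{M}(\delta_{1},\delta_{2}).
\]

\emph{Step 3: the coefficient at infinity.} The matrices $\Lambda'$ and $h$ anticommute with $\Lambda$, and $\Lambda^{2}=\lambda$. So a fixed conjugation by $1+(\text{degree}\leq-2)$ brings $\Lax$, at the given point, to $\lambda\Lambda+(\text{negative degree})$. It does not change the part $D_{i}=\frac12\delta_{i}U\Lambda'+\frac14\delta_{i}\dot Uh$ of nonnegative degree in $\delta_{i}\Lax$. After this conjugation, the part of $Y_{i}$ that anticommutes with $\Lambda$ is $D_{i}\Lambda/(2\lambda^{2})$ up to degree $\leq-4$. Hence, up to degree $\leq-3$,
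\[
\phi=\tr\bigl([Y_{2},\lambda\Lambda]\,Y_{1}\bigr)=\frac{\tr(D_{2}D_{1}\Lambda)}{2\lambda^{2}}=\frac{1}{8\lambda}\tr\bigl(\delta_{1}\dot U\,\delta_{2}U-\delta_{2}\dot U\,\delta_{1}U\bigr).
\]
Comparing the two values of the coefficient, we obtain $\omega(\delta_{1},\delta_{2})=0$.
\end{proof}

\section{Integrability of the second family}\label{sec:W}

\subsection{Reduction by a solvable group}
We show that the potential \eqref{eq:W} for $\Herm_{r+1}\HH$ arises from the equation $\ddot X=X^{2}$ on matrices of size $r+2$.

\begin{theorem}\label{thm:W}
If $J$ is not the Albert algebra, a very general solution for $W_{J,l}$ is isotropic.
\end{theorem}
\begin{proof}
After a complex rotation, a generic solution has $u$ in a fixed plane. For a spin factor the same is true of $y$. In view of the inclusions $\R\subset\CC\subset\HH$, it is therefore enough to take $J=\Herm_{r+1}\HH$ with $r\geq0$ and $l=2$, and to treat all solutions with $u_{1}+iu_{2}\not\equiv0$ and all solutions with $u\equiv0$.

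Let $\eta\in\HH^{r}$ be the off-diagonal column of $y$. Put $x=\sqrt2\,v$ and $u_{\pm}=(u_{1}\pm iu_{2})/\sqrt2$. The Hamiltonian becomes
\begin{equation}\label{eq:HW}
\begin{aligned}
H&=H_{0}+\dot u_{+}\dot u_{-}-vu_{+}u_{-},\\
H_{0}&=\tfrac12\tr\dot Z^{2}+|\dot\eta|^{2}+\dot v^{2}-\tfrac13\tr Z^{3}-\ip{(2Z+5v)\eta}{\eta}-\tfrac{16}3v^{3}.
\end{aligned}
\end{equation}
The Liouville form is $\vartheta_{0}+\dot u_{+}du_{-}+\dot u_{-}du_{+}$, where $\vartheta_{0}=\ip{\dot Z}{dZ}+2\ip{\dot\eta}{d\eta}+2\dot v\,dv$. Fix the value of the first integral $m=\frac12(u_{+}\dot u_{-}-u_{-}\dot u_{+})$, and put $k=u_{+}u_{-}$ and $w=-\dot u_{+}/u_{+}$. Up to a closed $1$-form, the Hamiltonian and the Liouville form are then the pull-backs of
\begin{equation}\label{eq:Hm}
H_{m}=H_{0}+k(w^{2}-v)-2mw,\qquad \vartheta_{0}+k\,dw .
\end{equation}
For $m=0$ the hypersurface $k=0$ is invariant, and it projects onto the system with $u\equiv0$. So it suffices to show that every solution of \eqref{eq:Hm} is isotropic.

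Realize the complexification of $\Herm_{r+2}\HH$ by the matrices over $\HH\otimes\CC$ that are self-adjoint for the form $\left(\begin{smallmatrix}0&0&1\\0&-1&0\\1&0&0\end{smallmatrix}\right)$, with blocks of sizes $1,r,1$. Let $B$ be the group of block upper triangular isometries with diagonal $(\alpha,1,\alpha^{-1})$, $\alpha\in\CC^{\times}$. It acts by symmetries of $\dot X=P$, $\dot P=X^{2}$. In terms of the first integral $K=[X,P]$, the set
\[
\mathcal C=\{K_{21}=0,\ K_{31}=0,\ \operatorname{Re}K_{11}=m\}
\]
is a $B$-invariant level set of the momentum map. Here $\operatorname{Re}$ denotes the scalar part of a quaternion. A point of $\mathcal C$ with $X_{31}\neq0$ is brought by an element of $B$, unique up to the sign of $\alpha$, to the form
\[
X=\begin{pmatrix}s&-\beta^{*}&g\\0&Z&\beta\\1&0&s\end{pmatrix},\qquad
P=\begin{pmatrix}p&-\chi^{*}&p'\\ \eta&\dot Z&\chi\\2w&-\eta^{*}&p\end{pmatrix}.
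\]
Here $s,g,w,p'$ are scalars, and the three conditions defining $\mathcal C$ say that
\[
\chi=(Z-s)\eta+2w\beta,\qquad p\ \text{is a scalar},\qquad p'=2wg-\ip{\beta}{\eta}-m .
\]
On this slice the Liouville form $\operatorname{Re}\tr P\,dX$ and the Hamiltonian $\operatorname{Re}\tr(\frac12P^{2}-\frac13X^{3})$ equal
\begin{gather*}
\ip{\dot Z}{dZ}+2p\,ds-2\ip{\eta}{d\beta}+2w\,dg,\\
\tfrac12\tr\dot Z^{2}-\tfrac13\tr Z^{3}+|\beta-3w\eta|^{2}-\ip{(2Z-2s+9w^{2})\eta}{\eta}+p^{2}-\tfrac23s^{3}+2g(2w^{2}-s)-2mw .
\end{gather*}
Make the invertible polynomial change of variables
\begin{align*}
s&=3w^{2}-v,& \beta&=\dot\eta+3w\eta,\\
p&=6w^{3}-6wv-\dot v,& g&=9w^{4}-18w^{2}v-6w\dot v-3v^{2}-\tfrac32|\eta|^{2}-\tfrac12k .
\end{align*}
Direct substitution turns the Hamiltonian into $H_{m}$, and the Liouville form into $\vartheta_{0}+k\,dw$ plus an exact form.

Thus \eqref{eq:Hm} is the Hamiltonian reduction of the matrix system by $B$. Every solution of it lifts to a curve in the product of $B$ and the slice whose image in $\mathcal C$ is a solution of the matrix system. The two symplectic forms have the same pull-back to this product. The result now follows from Theorem~\ref{thm:V}.
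\end{proof}

\subsection{The Albert algebra}
There is no Jordan algebra $\Herm_{4}\OO$, so the reduction is not available for $J=\Herm_{3}\OO$. Instead we show that, modulo symmetries, this case has the same dynamics as the quaternionic one.

\begin{theorem}\label{thm:albert}
If $J=\Herm_{3}\OO$, a very general solution for $W_{J,l}$ is isotropic.
\end{theorem}
\begin{proof}
Let $\FF$ be $\HH$ or $\OO$. For $\Herm_{3}\FF$ the Hamiltonian has the form \eqref{eq:HW}, with the obvious change in the terms containing $u\in\R^{l}$, where $Z\in\Herm_{2}\FF$ and $\eta\in\FF^{2}$. Let $Z_{1},Z_{2}$ be the trace-free parts of $Z,\dot Z$, and put $\eta_{1}=\eta$, $\eta_{2}=\dot\eta$. Denote by $\mathcal X_{\FF}$ the complex symplectic space of these variables. Its dimension is $26$ or $50$. A trace-free matrix $A$ acts on $\FF^{2}$ as a symmetric operator with square $\frac12|A|^{2}$. For an orthonormal basis $(A_{\alpha})$ of such matrices, $\sum_{\alpha}\ip{A_{\alpha}\eta}{\eta}^{2}=\frac12|\eta|^{4}$.

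Consider the twelve functions
\[
S_{ab}=\ip{Z_{a}}{Z_{b}},\qquad T_{ij}=\ip{\eta_{i}}{\eta_{j}},\qquad G_{a,ij}=\ip{Z_{a}\eta_{i}}{\eta_{j}},\qquad a,b,i,j\in\{1,2\}.
\]
The Hamiltonian is the same function of these and of the variables outside $\mathcal X_{\FF}$ for both choices of $\FF$. The $S_{ab}$ and $T_{ij}$ span a Lie algebra $\mathfrak{sl}_{2}\oplus\mathfrak{sl}_{2}$, and the $G_{a,ij}$ span its module $\mathcal G=(2,3)$. We have $\bigwedge^{2}\mathcal G=(3,3)\oplus(1,5)\oplus(1,1)$. On the first two summands the Poisson bracket is determined by its values on highest weight vectors, which are $\{G_{1,11},G_{1,12}\}$ and $\{G_{1,11},G_{2,11}\}$. By the two identities above these are multiples of $S_{11}T_{11}$ and $T_{11}^{2}$, with constants that do not depend on $\FF$. Hence
\[
\{G,G'\}=\mathcal Q(G,G')+\epsilon(G,G')\,\Theta,\qquad G,G'\in\mathcal G .
\]
Here $\mathcal Q$ is a quadratic expression in $S$ and $T$ that does not depend on $\FF$, $\epsilon$ is the invariant symplectic form on $\mathcal G$, and $\Theta$ is a quartic polynomial commuting with $S$ and $T$. Given $G''$, choose $G,G'$ that are $\epsilon$-orthogonal to it and satisfy $\epsilon(G,G')=1$. The Jacobi identity then expresses $\{\Theta,G''\}$ through the known brackets. So our thirteen functions have the same brackets for $\HH$ and for $\OO$.

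They are algebraically independent in both cases. Indeed, $\Theta$ is a nonzero multiple of $\Theta_{0}=\ip{Z_{1}\eta_{1}}{Z_{2}\eta_{2}}-\ip{Z_{2}\eta_{1}}{Z_{1}\eta_{2}}$ plus a quartic form in the $\eta_{i}$. By scaling the $\eta_{i}$ it suffices to prove independence with $\Theta_{0}$ in place of $\Theta$. Take for $Z_{1},Z_{2}$ a basis of the trace-free matrices with scalar entries. Then $T$, $G$ and $\Theta_{0}$ determine, and are determined by, the ten inner products of the four entries of $\eta_{1},\eta_{2}$. These are independent because $\dim\FF\geq4$. We thus obtain dominant Poisson maps $\pi:\mathcal X_{\FF}\to\CC^{13}$ to one and the same Poisson variety.

The group $\mathrm{Sp}(2)\times\mathrm{Sp}(1)$, of dimension $13$ and rank $3$, or $\mathrm{Spin}(9)$, of dimension $36$ and rank $4$, acts on $\mathcal X_{\FF}$ and preserves $\pi$. Its generic stabilizer is finite. Indeed, fixing $Z_{1},Z_{2}$ leaves $\mathrm{Spin}(4)$ or $\mathrm{Spin}(7)$, acting on four vectors of $\FF$. So on a generic level set $\mathcal F$ of the momentum map, $\omega$ has rank
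\[
26-13-3=50-36-4=10,
\]
and its kernel is tangent to the group orbits. The Hamiltonian fields of the thirteen functions are tangent to $\mathcal F$. For $\HH$ they span $T\mathcal F$, so the Poisson structure of $\CC^{13}$ has generic rank $10$. It follows that in both cases they span $T\mathcal F$ modulo the kernel. Hence, generically, $\pi$ maps $\mathcal F$ to a symplectic leaf, and $\omega|_{\mathcal F}$ is the pull-back of the form on this leaf.

Extend $\pi$ by the identity in the remaining variables. A very general solution for $\OO$ has the same image as a very general solution for $\HH$, and the closure of each lies in a level set of the momentum map. The quaternionic solution is isotropic by Theorem~\ref{thm:W}. So the form on the leaf vanishes on the closure of the common image, and the octonionic solution is isotropic as well.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mthm:A}]
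Clearly (ii) implies (i), and we saw in Subsection~\ref{ssec:end} that (i) implies (iii). By Theorems~\ref{thm:V}, \ref{thm:W} and \ref{thm:albert}, the forms \eqref{eq:V} and \eqref{eq:W} are integrable with rational first integrals. So is the zero form, and the property is preserved under multiplication by constants and under orthogonal sums. Hence (iii) implies (ii).
\end{proof}

\section{Concluding remarks}

\noindent\textbf{Summary.}~
An indecomposable real integrable cubic potential is governed by any one of its maximal idempotents. If the Kovalevskaya exponents there are integers, the idempotent manifold is the manifold of primitive idempotents of a simple Jordan algebra, and the rest of the space is a module. Otherwise the idempotent is isolated, and a rank-one condition singles out the forms \eqref{eq:W}. Positivity of the metric is used to produce the idempotent, to bound its indices, and repeatedly to conclude that a vector of zero length vanishes.

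\medskip\noindent\textbf{Questions.}~
\begin{itemize}
\item[(1)] For the listed potentials we have proved integrability in the sense of Definition~\ref{def:int}. Does each of them also have a complete \emph{involutive} set of \emph{polynomial} first integrals?
\item[(2)] There are further integrable cubic potentials with complex coefficients, already in two and three variables \cite{MP04,Pr2}. Do those with finitely many idempotents also arise from matrix systems by a reduction like that of Section~\ref{sec:W}?
\item[(3)] For quartic potentials the lattice of $\wp$ is replaced by the square lattice. What is the analogue of Theorem~\ref{mthm:A}?
\end{itemize}

\begin{thebibliography}{99}

\bibitem{AR} M.~Antonowicz and S.~Rauch-Wojciechowski, \emph{Bi-Hamiltonian formulation of the H\'enon--Heiles system and its multidimensional extensions}, Phys. Lett. A \textbf{163} (1992), 167--172.

\bibitem{AZ} M.~Ayoul and N.~T. Zung, \emph{Galoisian obstructions to non-Hamiltonian integrability}, C. R. Math. Acad. Sci. Paris \textbf{348} (2010), 1323--1326; arXiv:0901.4586.

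\bibitem{BS} S.~P. Balandin and V.~V. Sokolov, \emph{On the Painlev\'e test for non-Abelian equations}, Phys. Lett. A \textbf{246} (1998), 267--272.

\bibitem{BR} M.~B{\l}aszak and S.~Rauch-Wojciechowski, \emph{A generalized H\'enon--Heiles system and related integrable Newton equations}, J. Math. Phys. \textbf{35} (1994), 1693--1709.

\bibitem{Bonnet} P.~Bonnet, \emph{Minimal invariant varieties and first integrals for algebraic foliations}, Bull. Braz. Math. Soc. \textbf{37} (2006), 1--17.

\bibitem{Combot} T.~Combot, \emph{Integrable homogeneous potentials of degree $-1$ in the plane with small eigenvalues}, arXiv:1110.6130.

\bibitem{FK} J.~Faraut and A.~Kor\'anyi, \emph{Analysis on symmetric cones}, Oxford University Press, 1994.

\bibitem{Fordy} A.~P. Fordy, \emph{The H\'enon--Heiles system revisited}, Physica D \textbf{52} (1991), 204--210.

\bibitem{FT} D.~J.~F. Fox and V.~G. Tkachev, \emph{Idempotent manifolds and quadratic flows of cubic forms with radial infinity-Laplacian}, arXiv:2611.41364.

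\bibitem{Jacobson} N.~Jacobson, \emph{Structure and representations of Jordan algebras}, Amer. Math. Soc. Colloq. Publ., vol.~39, 1968.

\bibitem{KP} I.~M. Krichever and D.~H. Phong, \emph{Symplectic forms in the theory of solitons}, Surveys in Differential Geometry IV, International Press, 1998, 239--313.

\bibitem{MP04} A.~J. Maciejewski and M.~Przybylska, \emph{All meromorphically integrable 2D Hamiltonian systems with homogeneous potential of degree 3}, Phys. Lett. A \textbf{327} (2004), 461--473.

\bibitem{MP09} A.~J. Maciejewski and M.~Przybylska, \emph{Differential Galois theory and integrability}, arXiv:0912.1046.

\bibitem{MF} A.~S. Mishchenko and A.~T. Fomenko, \emph{Generalized Liouville method of integration of Hamiltonian systems}, Funct. Anal. Appl. \textbf{12} (1978), 113--121.

\bibitem{MR} J.~J. Morales-Ruiz and J.-P. Ramis, \emph{A note on the non-integrability of some Hamiltonian systems with a homogeneous potential}, Methods Appl. Anal. \textbf{8} (2001), 113--120.

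\bibitem{MRS} J.~J. Morales-Ruiz, J.-P. Ramis and C.~Sim\'o, \emph{Integrability of Hamiltonian systems and differential Galois groups of higher variational equations}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{40} (2007), 845--884.

\bibitem{Pr1} M.~Przybylska, \emph{Finiteness of integrable $n$-dimensional homogeneous polynomial potentials}, Phys. Lett. A \textbf{369} (2007), 180--187; arXiv:nlin/0701059.

\bibitem{Pr2} M.~Przybylska, \emph{Darboux points and integrability of homogeneous Hamiltonian systems with three and more degrees of freedom}, Regul. Chaotic Dyn. \textbf{14} (2009), 263--311.

\bibitem{Pr3} M.~Przybylska, \emph{Darboux points and integrability of homogeneous Hamiltonian systems with three and more degrees of freedom. Nongeneric cases}, Regul. Chaotic Dyn. \textbf{14} (2009), 349--388; arXiv:0903.5069.

\bibitem{RGC} V.~Ravoson, L.~Gavrilov and R.~Caboz, \emph{Separability and Lax pairs for H\'enon--Heiles system}, J. Math. Phys. \textbf{34} (1993), 2385--2393.

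\bibitem{Sakamoto} K.~Sakamoto, \emph{Planar geodesic immersions}, T\^ohoku Math. J. \textbf{29} (1977), 25--56.

\bibitem{Svinolupov} S.~I. Svinolupov, \emph{Jordan algebras and generalized Korteweg--de Vries equations}, Theoret. and Math. Phys. \textbf{87} (1991), 611--620.

\end{thebibliography}

\end{document}
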